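\documentclass[preprint,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newdefinition{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\mathcal{K}^{\mathrm{bp}}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\rest}{\mathbin{\restriction}}
\DeclareMathOperator{\tp}{ga-tp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\col}{col}

\begin{document}

\begin{frontmatter}

\title{Superstability Is a Dividing Line for Abstract Elementary Classes with Amalgamation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the main candidate definitions of superstability for abstract elementary classes with amalgamation are eventually equivalent. We work in ZFC and assume neither tameness nor categoricity. Let $h(\theta)=\beth_{(2^\theta)^+}$.

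\begin{theorem}\label{main}
Let $\K$ be an abstract elementary class with amalgamation, joint embedding and no maximal models, and let $\kappa=\sup_{n<\omega}h^n(\LS(\K))$. Either all of the following hold for every $\mu>\kappa$, or all of them fail for every sufficiently large $\mu$.
\begin{enumerate}
\item[(a)] $\K$ is $\mu$-superstable.
\item[(b)] $\K$ is $\mu$-superstable and has $\mu$-symmetry.
\item[(c)] $\K$ is $\mu$-stable and all limit models of cardinality $\mu$ are isomorphic.
\item[(d)] Unions of increasing chains of $\mu$-saturated models are $\mu$-saturated.
\item[(e)] For some Ehrenfeucht--Mostowski template of size $\kappa$, every linear order of cardinality $\mu$ generates a saturated model.
\end{enumerate}
The first alternative is equivalent to stability in all sufficiently large cardinals, and to the existence of superlimits in all sufficiently large cardinals.
\end{theorem}

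We also prove the matching non-structure theorem.

\begin{theorem}\label{many}
If the second alternative holds and no measurable cardinal is $\leq\LS(\K)$, then $\K$ has $2^\lambda$ non-isomorphic models of cardinality $\lambda$ for every sufficiently large regular $\lambda$.
\end{theorem}
\end{abstract}

\begin{keyword}
abstract elementary classes \sep superstability \sep saturated models \sep limit models \sep non-structure
\MSC[2020] 03C48 \sep 03C45 \sep 03C50 \sep 03C55
\end{keyword}

\end{frontmatter}

Two theorems make superstability a dividing line for first-order theories. The first says that its many definitions agree. Among them are stability on a tail of cardinals, local character of forking, and the preservation of saturation under unions of chains \cite{Sh90,AG}. The second says that an unsuperstable theory has the maximal number of models in every large cardinal \cite[Chapter VIII]{Sh90}.

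For abstract elementary classes (AECs), VanDieren \cite{Va-union} proposed $\mu$-superstability together with $\mu$-symmetry as a dividing line. She supported the proposal by deriving the saturation of unions of chains from these properties. She also pointed to two gaps in the picture. The competing definitions, which include Shelah's superlimits and solvability \cite[Chapters N and IV]{Sh09}, might mark different dividing lines, and there was no non-structure theory for the failure of any of them. Theorems \ref{main} and \ref{many} address these two problems.

The closest earlier results need tameness or a categoricity-like hypothesis. Grossberg and Vasey \cite{GV}, building on \cite{BV}, proved the equivalence of the definitions for stable \emph{tame} classes, and Vasey \cite{Vas18} added stability on a tail to their list. Their threshold, which is below $h(\LS(\K))$ for $\LS(\K)$-tame classes, is better than ours. Without tameness, it is known that categoricity or solvability in a cardinal gives superstability below it \cite{ShVi,BGVV,Vas17}, and that superstability on a long interval gives symmetry \cite{VV}. On the non-structure side, Grossberg and Shelah \cite{GS} treat infinitary theories in which a sequence of formulas defines a tree. A proof of the eventual categoricity conjecture has recently been announced \cite{OAI}. We do not use it.

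Our theorems replace categoricity by the assumption that the number of models is not maximal. They also transfer superstability upward.

\begin{corollary}\label{transfer}
For every cardinal $\sigma$ there is a cardinal $\chi$ with the following property. Let $\K$ be as in Theorem \ref{main}, with $\LS(\K)\leq\sigma$. Suppose that
\begin{enumerate}
\item one of (a)--(e) holds for a single $\mu\geq\chi$, or
\item no measurable cardinal is $\leq\LS(\K)$, and $\K$ has fewer than $2^\lambda$ models of cardinality $\lambda$ for a single regular $\lambda\geq\chi$.
\end{enumerate}
Then (a)--(e) hold for every $\mu>\kappa$.
\end{corollary}

The corollary follows because, up to renaming symbols, there is only a set of AECs with $\LS(\K)\leq\sigma$. So the words ``sufficiently large'' in the two theorems can be made uniform.

The proofs turn on one property, which says that every Galois type over an Ehrenfeucht--Mostowski model is realized in a larger Ehrenfeucht--Mostowski model over the same linear order (Definition \ref{bep}). If it holds in $\K$, then it also holds in the class of blueprints for $\K$, which is itself an AEC. A saturated member of that class generates saturated models of $\K$ in all cardinals $\geq\kappa$. If the property fails, we find a chain of saturated models whose union is not saturated. From a countable such chain we build a blueprint indexed by the branches of a tree.

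Section \ref{sec:background} collects the background. In Section \ref{sec:op} we reduce the order property to one variable, and in Section \ref{sec:av} we develop average types without tameness. Section \ref{sec:trees} constructs the tree blueprint. The two sides of Theorem \ref{main} are proved in Sections \ref{sec:structure} and \ref{sec:failure}, and Theorem \ref{many} is proved in Section \ref{sec:many}. We close with the questions that remain.

\section{Background}\label{sec:background}

Throughout, $\K$ is an AEC with amalgamation, joint embedding and no maximal models, and $\C$ is its monster model. We use the basic theory in \cite{Ba}. To \emph{place} a model is to $\K$-embed it in $\C$, and we usually suppress the embedding. We write $a\equiv_C a'$ if an automorphism of $\C$ fixes $C$ pointwise and sends $a$ to $a'$.

The letters $\theta,\chi,\lambda,\mu$ denote cardinals $\geq\LS(\K)$, and
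\[
\theta^*=h(h(\theta))^+ .
\]
A \emph{$\theta$-tuple} has at most $\theta$ entries. There are at most $2^\theta$ types of $\theta$-tuples over a set of size $\theta$. A $\theta^+$-saturated model realizes all of them when the set lies inside it. Products of linear orders are lexicographic, so $J\times X$ consists of $J$ consecutive copies of $X$.

\begin{definition}
$\K$ is \emph{$\mu$-superstable} if it is Galois-stable in $\mu$ and the following holds. Let $\delta<\mu^+$ be a limit ordinal, and let $\langle M_i\mid i<\delta\rangle$ be an increasing chain of limit models in $\K_\mu$ with each $M_{i+1}$ universal over $M_i$. Then for every type over $\bigcup_iM_i$ there is an $i$ such that the type does not $\mu$-split over $M_i$.

A \emph{superlimit} in $\mu$ is a universal model $M\in\K_\mu$ such that the union of any increasing chain of length $<\mu^+$ of copies of $M$ is a copy of $M$.
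\end{definition}

Symmetry, which was introduced in \cite{Va-sym}, enters only through the following results.

\begin{fact}\label{facts}\leavevmode
\begin{enumerate}
\item \emph{(\cite[Theorem 2.2.1]{ShVi}, \cite{BGVV}; in this form, \cite{Vas17}.)} Let $\lambda>\LS(\K)$. Suppose that, for some Ehrenfeucht--Mostowski template of size $\LS(\K)$, every linear order of cardinality $\lambda$ generates a model universal in $\K_\lambda$. Then $\K$ is $\mu$-superstable whenever $\LS(\K)\leq\mu<\lambda$.
\item \emph{(\cite{VV}.)} If $\K$ is superstable in every cardinal in $[\mu,h(\mu))$, then $\K$ has $\mu$-symmetry.
\item \emph{(\cite{Va-sym,Va-union}.)} If $\K$ is $\mu$-superstable with $\mu$-symmetry, then all limit models in $\K_\mu$ are isomorphic. If $\K$ is $\mu$- and $\mu^+$-superstable with $\mu^+$-symmetry, then unions of increasing chains of $\mu^+$-saturated models are $\mu^+$-saturated.
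\item \emph{(\cite[Section 5]{Bo14}.)} Let $\delta>\LS(\K)$ be measurable and let $\langle M_i\mid i<\delta\rangle$ be increasing. Two types over $\bigcup_iM_i$ that agree on each $M_i$ are equal.
\end{enumerate}
\end{fact}

We treat blueprints as functors, following \cite{MP} and \cite{BoER}.

\begin{definition}
Let $1\leq\rho\leq\omega$. A \emph{$\rho$-tree} is a linear order $B$ with a function $\Delta:[B]^2\to\rho$ such that $\Delta(x,z)=\min(\Delta(x,y),\Delta(y,z))$ whenever $x<y<z$. A \emph{fan of level $k$} is a nonempty subset on whose pairs $\Delta$ is constantly $k$. A tree is \emph{$\Xi$-colored} if it also carries a function $\col$ into the ordinal $\Xi$. Embeddings preserve all of this structure.
\end{definition}

The points of a tree should be thought of as branches. The standard example is a subset of ${}^\rho L$, for a linear order $L$, ordered lexicographically and with $\Delta$ the first place of disagreement. A $1$-tree is just a linear order, and an $n$-tree is also an $(n+1)$-tree.

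\begin{definition}
A \emph{blueprint} on one of these classes of trees is a functor $\Phi$ from that class to $\K$, with $\K$-embeddings as morphisms, such that $\Phi(B)$ is the union of the images of the $\Phi(t)$ for finite $t\subseteq B$. Its \emph{size} is $\LS(\K)+\sup_t\|\Phi(t)\|$, the supremum being over finite $t$. We write $\Phi\leq\Psi$ when a natural family of $\K$-embeddings $\Phi(B)\to\Psi(B)$ is given. A blueprint on linear orders is called \emph{linear}.
\end{definition}

Any functor on finite trees extends to a blueprint by direct limits. We regard $\Phi(B')$ as a submodel of $\Phi(B)$ when $B'\subseteq B$. For a tuple $a$ in the value of $\Phi$ at the one-point tree, $a_x$ denotes its copy in $\Phi(\{x\})$. If $\Phi(B)$ has been placed, every isomorphism between subsets of $B$ induces a map that extends to an automorphism of $\C$.

The next lemma is Morley's method for trees of finite height; compare \cite{GS,BoER}. We make ${}^n\Lambda\times\Xi$ a $\Xi$-colored $n$-tree by setting $\col(x,\xi)=\xi$ and letting each $\{x\}\times\Xi$ be a fan of level $n-1$.

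\begin{lemma}\label{extract}
Let $1\leq n<\omega$, $|\Xi|\leq\theta$, $\Lambda\geq h(\theta)$ and $B={}^n\Lambda\times\Xi$. For finite $t\subseteq B$ let $N_t\in\K_{\leq\theta}$, with $N_s\preceq_\K N_t$ for $s\subseteq t$. Let $N_t^+$ be any expansion of $N_t$ to a fixed vocabulary of size $\leq\theta$.

Then there is a blueprint $\Psi$ of size $\leq\theta$ on $\Xi$-colored $n$-trees, with expansions $\Psi^+(t)$ that depend only on the isomorphism type of $t$, such that for each finite $t$ there is an embedding $g:t\to B$ with
\[
\langle\Psi^+(s)\mid s\subseteq t\rangle\cong\langle N^+_{g[s]}\mid s\subseteq t\rangle .
\]
\end{lemma}

\begin{proof}
We may assume that each $N_t^+$ names all its elements. To a finite $t\subseteq{}^n\Lambda$ attach the following label: the function which sends each $c:t\to\Xi$ to the isomorphism type of the system of the $N_s^+$, for $s$ contained in the graph of $c$. There are at most $2^\theta$ labels.

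By \cite[Appendix, Theorem 2.6]{Sh90}, for each $m$ there is $k<\omega$ with the following property. If the subsets of size $\leq m$ of ${}^n(\beth_k(\chi)^+)$ are given $\chi$ labels, then on some copy of ${}^n(\chi^+)$ the label depends only on the isomorphism type of the subset.

Since $\cf h(\theta)>2^\theta$, we can therefore choose a label $d(t)$ for each isomorphism type, by induction on $|t|$, so that the following holds. For all $m<\omega$ and $\chi<h(\theta)$, there is a copy of ${}^n\chi$ in ${}^n\Lambda$ whose subsets of size $\leq m$ are labeled according to $d$. The systems described by the labels $d(t)$ are rigid and cohere under restriction. So they define a functor on finite colored trees.
\end{proof}

We say that we \emph{extract} $\Psi$, \emph{retaining} certain data, when we choose the $N_t\preceq_\K\C$ to contain the data and record the data in the expansions. We shall retain three kinds of data.
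\begin{itemize}
\item A set, which we put in $N_\emptyset$. We identify $\Psi(\emptyset)$ with $N_\emptyset$.
\item Coherent placements of the models $\Phi(t)$, where $\Phi$ is a blueprint and $t$ ranges over the finite subsets of $B$ of a given kind. These yield a natural embedding of $\Phi$ in $\Psi$ on trees of that kind.
\item Automorphisms of $\C$. We close each $N_t$ under them and their inverses, and obtain automorphisms of every $\Psi(B')$. An automorphism attached to a point $x$ is recorded in those $N_t$ with $x\in t$.
\end{itemize}
An equation among the data that holds for all finite $t\subseteq B$ holds also in $\Psi$. Blueprints $\Theta(X,Y)$ in two linear orders are extracted in the same way, by using two colors and evaluating at $X+Y$.

Let $\Kb$ be the class of linear blueprints. We view each as the structure with sorts $\Phi(n)$, for $n<\omega$, and with the maps induced by order embeddings. We order $\Kb$ by $\preceq_\K$ in each sort. Then $\Kb$ is an AEC with L\"owenheim--Skolem number $\LS(\K)$. It has amalgamation and joint embedding: amalgamate the values at a large ordinal and extract. It has no maximal models, since constant functors of every size belong to it. So everything we prove about $\K$ applies to $\Kb$. A linear blueprint for $\Kb$ is the same thing as a blueprint for $\K$ in two linear orders.

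\section{The Order Property}\label{sec:op}

\begin{definition}
Let $\sigma\geq1$ be a cardinal. $\K$ has the \emph{$\sigma$-order property} if there are a linear blueprint $\Phi$, a tuple $a$ in $\Phi(1)$ of any length, and a $\sigma$-tuple $c$ in $\Phi(1)$, such that $a_0c_1\not\equiv a_1c_0$. It has the \emph{order property} if it has the $\sigma$-order property for some $\sigma$.

An \emph{EM sequence} is a sequence $\langle a_i\mid i\in I\rangle$, where $I$ is well ordered, $\Phi$ is a linear blueprint, $a$ is a tuple in $\Phi(1)$, and $\Phi(I)$ has been placed.
\end{definition}

EM sequences are the strictly indiscernible sequences of \cite{Sh394}. They can be prolonged, and their subsequences and automorphic images are again EM sequences. If $a$ is a $\theta$-tuple, we may take $\Phi$ of size $\leq\theta$.

By Lemma \ref{extract}, to obtain the order property it suffices to find $\theta$-tuples $\langle a_ic_i\mid i<h(\theta)\rangle$ with $a_ic_j\not\equiv a_jc_i$ for all $i<j$. The following argument is standard.

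\begin{lemma}\label{converge}
Suppose that the $\sigma$-order property fails, $\sigma\leq\theta$, and $c$ is a $\sigma$-tuple. In any EM sequence of $\theta$-tuples, all but at most $h(\theta)$ terms have the same type over $c$.
\end{lemma}

\begin{proof}
Otherwise two values $r_0\neq r_1$ of $\tp(a_ic)$ each occur $h(\theta)^+$ times. After possibly exchanging them, we find $I_0<I_1$, both of order type $h(\theta)$, with $\tp(a_ic)=r_k$ for $i\in I_k$. For $j\in I_0$, the isomorphism from $\{i\in I_0\mid i\leq j\}\cup I_1$ onto $I_0$ induces an automorphism of $\C$. Let $c_j$ be the image of $c$. For $i,j\in I_0$, the type $\tp(a_ic_j)$ is $r_0$ if $i\leq j$ and $r_1$ if $i>j$. This gives the $\sigma$-order property.
\end{proof}

\begin{proposition}\label{one variable}
The order property implies the $1$-order property.
\end{proposition}

\begin{proof}
Let $\Phi$, $a$ and $c=\langle c^\alpha\mid\alpha<\sigma\rangle$ witness the order property, and suppose that the $1$-order property fails. For $\alpha\leq\sigma$ we build linear blueprints $\Phi_\alpha$, two-variable blueprints $\Theta_\alpha$, and natural embeddings
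\[
j_\alpha:\Phi_\alpha(X+Y)\to\Theta_\alpha(X,Y),
\]
all increasing and continuous in $\alpha$. We start with $\Phi_0=\Phi$ and $\Theta_0(X,Y)=\Phi(X+\{*\}+Y)$. We require that $c^\alpha_*\in j_{\alpha+1}[\Phi_{\alpha+1}(\emptyset)]$.

Given stage $\alpha$, put $b=c_*^\alpha$ and $\Phi_{\alpha+1}(X)=\Theta_\alpha(X,\emptyset)$. This blueprint extends $\Phi_\alpha$ through $j_\alpha$. Fix $X$ and $Y$, and let $\lambda$ be large. In $\Theta_\alpha(X+\lambda\times Y,\ \lambda\times Y)$ there are $\lambda+\lambda$ consecutive copies $Y_i$ of $Y$. The models $j_\alpha[\Phi_\alpha(X+Y_i)]$, viewed as tuples, form an EM sequence. Their type over $b$ is constant on each half of the sequence, so by Lemma \ref{converge} it is constant.

Hence $\Theta_\alpha(X+Y,\emptyset)$ and $\Theta_\alpha(X,Y)$ can be amalgamated over $\Phi_\alpha(X+Y)$ so that the two copies of $b$ coincide. Do this for large ordinals $X$ and $Y$, and extract, retaining both. This gives $\Theta_{\alpha+1}$ and $j_{\alpha+1}$.

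At the end, $c_*$ lies in $j_\sigma[\Phi_\sigma(\emptyset)]$. So $a_xc_*\equiv a_yc_*$ in $\Theta_\sigma(\{x\},\{y\})$. Since $x<*<y$, this contradicts $a_0c_1\not\equiv a_1c_0$.
\end{proof}

\section{Averages}\label{sec:av}

\emph{In this section we assume that $\K$ does not have the order property.}

Shelah developed averages for syntactic types \cite[Chapter V.A]{Sh09}, and Boney and Vasey \cite{BV} used tameness to apply them to Galois types. We need averages that are Galois types over sets of unbounded size. In place of tameness we use the fact that the Galois type of an EM sequence of any length is determined by a small blueprint.

Call an EM sequence of $\theta$-tuples \emph{long} if it has at least $\theta^*$ terms.

\begin{lemma}\label{average}
Let $\mathbf a$ be a long EM sequence of $\theta$-tuples and let $C$ be a set. There is a type $\Av(\mathbf a)\rest C$ over $C$ that is realized by all but at most $h(\theta+|C|)$ terms of every EM sequence having $\mathbf a$ as a subsequence.
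\end{lemma}

\begin{proof}
We may assume that $\mathbf a$ has order type $\theta^*$. By prolonging sequences and using Lemma \ref{converge}, we reduce to the following statement. Suppose that $\mathbf a+\mathbf b$ and $\mathbf a+\mathbf b'$ are EM sequences, that $\mathbf b$ and $\mathbf b'$ have length $h(\theta^*+|C|)$, and that their terms realize $r$ and $r'$ respectively over $C$. Then $r=r'$.

Let $\Phi$ and $\Phi'$ be blueprints of size $\theta$ for the two sequences. Extract along the common index set of $\mathbf b$ and $\mathbf b'$, retaining $C$, $\Phi(\theta^*+-)$ and $\Phi'(\theta^*+-)$. We get $\Psi$ and $b,b'$ in $\Psi(1)$. Place $\Psi(\lambda)$ over $\Psi(\emptyset)$, with $\lambda$ large. Then $b_i\models r$ and $b_i'\models r'$, and both $\mathbf a+\langle b_i\rangle_i$ and $\mathbf a+\langle b_i'\rangle_i$ are EM sequences.

Put $\gamma=h(\theta)$ and $D=\langle b_i\mid i<\gamma\rangle$. Cut each of these two sequences into consecutive blocks of length $\gamma$. This gives two EM sequences of $\gamma$-tuples, which share the $h(\gamma)^+$ blocks of $\mathbf a$. The blocks of $\langle b_i\mid i\geq\gamma\rangle$ all have one type over $D$, and so do the blocks of $\langle b'_i\mid i\geq\gamma\rangle$. By Lemma \ref{converge}, some block of $\mathbf a$ has both types. Thus, for $\nu=\gamma$,
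\begin{equation}\label{switch}
\langle b_i\mid i<\nu+\nu\rangle\equiv\langle b_i\mid i<\nu\rangle+\langle b_i'\mid\nu\leq i<\nu+\nu\rangle .
\end{equation}

Choose $\Psi_0\leq\Psi$ of size $\theta$ containing $b$ and $b'$. Extract along $\gamma$, retaining the blueprint $X\mapsto\Psi_0(X+X)$ and an automorphism witnessing \eqref{switch}. It follows that \eqref{switch} holds for every ordinal $\nu$. So the right side of \eqref{switch} is always an EM sequence. For large $\nu$, Lemma \ref{converge} gives $r=r'$.
\end{proof}

An \emph{average} is an assignment $C\mapsto\Av(\mathbf a)\rest C$. It is invariant under the automorphisms that fix $\mathbf a$, and long subsequences of $\mathbf a$ have the same average.

If $\mathbf a$ is a long EM sequence coming from $\Phi(I)$, then
\begin{equation}\label{widen}
a_i\models\Av(\mathbf a)\rest\Phi(I\setminus\{i\}).
\end{equation}
To see this, replace $i$ by a very long interval. All the new terms have the type of $a_i$ over $\Phi(I\setminus\{i\})$, so Lemma \ref{average} applies. We call this argument \emph{widening} $i$.

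\begin{lemma}\label{chains}
Let $p_i$, for $i<\alpha$, be averages invariant over $C$. For $k=0,1$ let $\langle Q^k_i\mid i\leq\alpha\rangle$ be an increasing continuous chain of models containing $C$, and let $a_i^k$ be a tuple in $Q^k_{i+1}$ realizing $p_i\rest Q_i^k$. Then $\langle a^0_i\mid i<\alpha\rangle\equiv_C\langle a^1_i\mid i<\alpha\rangle$.
\end{lemma}

\begin{proof}
We build increasing continuous embeddings $f^k_i:Q_i^k\to\C$ over $C$ such that $f^0_{i+1}(a^0_i)=f^1_{i+1}(a^1_i)$. At step $i$, let $z$ realize $p_i$ over $f^0_i[Q^0_i]\cup f^1_i[Q^1_i]$. By invariance, $f_i^k$ sends $\tp(a_i^k/Q_i^k)$ to a type realized by $z$. So $f_i^k$ extends to $Q^k_{i+1}$ with $a_i^k\mapsto z$.
\end{proof}

\begin{lemma}\label{recognize}
Let $\mathbf a$ be a long EM sequence coming from a blueprint $\Phi$ of size $\leq\theta$, and let $p=\Av(\mathbf a)$.
\begin{enumerate}
\item For each set $C$ there is $\Psi\geq\Phi$ of size $\leq\theta^*+|C|$, with $C\subseteq\Psi(\emptyset)\preceq_\K\C$, such that for $\alpha\geq\theta^*$ and any placement of $\Psi(\alpha)$ over $\Psi(\emptyset)$, the sequence $\langle a_i\mid i<\alpha\rangle$ in $\Psi(\alpha)$ has average $p$.
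\item Any long EM sequence with the same length and average as $\mathbf a$ has the same Galois type as $\mathbf a$.
\item Let $\langle b_i\mid i<\theta^*\rangle$ be an EM sequence coming from a blueprint $\Theta$. Suppose that $p$ is invariant over $\Theta(\emptyset)$ and that $b_i\models p\rest\Theta(i)$ for all $i$. Then the average of this sequence is $p$.
\item An average that agrees with $p$ on all sets of size $\leq\theta^*$ is equal to $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), prolong the first $\theta^*$ terms of $\mathbf a$ and extract, retaining $C$ and $\Phi(\theta^*+-)$.

For (2), apply (1) to both sequences over a set $C$ over which $p$ is invariant. This does not change their Galois types. Now use \eqref{widen} and Lemma \ref{chains}.

For (3), apply (1) with $C=\Theta(\emptyset)$. By \eqref{widen} and Lemma \ref{chains}, an automorphism over $C$ carries a sequence with average $p$ to $\langle b_i\rangle_i$. This automorphism fixes $p$.

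For (4), let $p$ be invariant over $C$, with $|C|\leq\theta^*$. Apply (1) to the other average over $C$. The models $\Psi(i)$, for $i<\theta^*$, have size $\leq\theta^*$, so (3) applies.
\end{proof}

We now attach an average to each type over a sufficiently saturated model. The first two steps of the proof follow Shelah's construction of convergent sequences.

\begin{proposition}\label{canonical}
Let $a$ be a $\theta$-tuple and let $M$ be $\lambda$-saturated, where $\lambda\geq h^5(\theta)$. There is a unique average $p$ such that
\begin{enumerate}
\item[(i)] $p$ is invariant over a submodel of $M$ of size $<\lambda$, and
\item[(ii)] $a\models p\rest C$ for every $C\subseteq M$ of size $\leq\theta^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that two averages satisfy (i) and (ii). Any set of size $\leq\theta^*$ can be moved into $M$ by an automorphism that fixes both of the submodels in (i). So the averages agree on such sets, and they are equal by Lemma \ref{recognize}(4).

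For existence, put $\chi=\theta^*$, $\gamma=h(\chi)$ and $\Lambda=h(\gamma)$. Then $\Lambda^\gamma=\Lambda<\lambda$.

\emph{Step 1.} There is $M_0\preceq_\K M$ of size $\leq\gamma$ such that, for all $\chi$-tuples $c,c'$ in $M$, $c\equiv_{M_0}c'$ implies $ac\equiv ac'$.

If not, choose $c_\beta,c'_\beta,a_\beta$ in $M$ for $\beta<\gamma$ as follows. The tuples $c_\beta$ and $c'_\beta$ have the same type over all earlier choices, and $ac_\beta\not\equiv ac'_\beta$. The tuple $a_\beta$ realizes the type of $a$ over all earlier choices. For $\alpha<\beta$ we then have $a_\alpha c_\beta\equiv a_\alpha c'_\beta$ and $a_\beta c_\alpha\not\equiv a_\beta c'_\alpha$. This gives the order property.

For any $\chi$-tuple $c$ in $\C$, define $s(c)=\tp(ac')$, where $c'$ is in $M$ and $c'\equiv_{M_0}c$. This depends only on $\tp(c/M_0)$.

\emph{Step 2.} Starting from $M_0$, choose an increasing chain $\langle M_\alpha\mid\alpha<\Lambda\rangle$ of submodels of $M$ of size $\leq\Lambda$. We require that $M_{\alpha+1}$ be $\gamma^+$-saturated and contain a realization $a_\alpha$ of $\tp(a/M_\alpha)$. For $i<\Lambda$ and $\xi<\gamma$ write $a_{i,\xi}=a_{\gamma\cdot i+\xi}$. Each row $\langle a_{i,\xi}\mid\xi<\gamma\rangle$ has the following property:
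\begin{equation}\label{row}
\text{if $c$ is a $\chi$-tuple and $\tp(a_{i,\xi}c)=r$ for all $\xi<\gamma$, then $r=s(c)$.}
\end{equation}
Indeed, let $c_\xi$ in $M_{\gamma\cdot i+\xi+1}$ realize the type of $c$ over $M_0$ and the $a_{i,\zeta}$ with $\zeta\leq\xi$. For $\zeta<\xi$ we have $\tp(a_{i,\zeta}c_\xi)=r$ and $\tp(a_{i,\xi}c_\zeta)=\tp(ac_\zeta)=s(c)$. These are equal because the order property fails.

\emph{Step 3.} Choose an increasing system of models $P_t$ of size $\leq\gamma$, for finite $t\subseteq\Lambda$, with $P_\emptyset=M_0$. We require that $P_t$ contain the rows indexed by $t$, and that $P_t\preceq_\K M_{\gamma\cdot i}$ whenever $t\subseteq i$. Choose automorphisms $f_{i,\xi}$ over $M_{\gamma\cdot i}$ that send $a_{i,0}$ to $a_{i,\xi}$.

Extract along $\Lambda$, retaining the $P_t$, the rows, and the $f_{i,\xi}$ attached to $i$. The $P_t$ yield a linear blueprint $P$ with $P(\emptyset)=M_0$. Place $P(\nu)$ over $M_0$, with $\nu$ large, and now let $a_{i,\xi}$ denote the entries of its rows. Each row is conjugate over $M_0$ to a row from Step 2, so it satisfies \eqref{row}. The retained automorphisms give $a_{i,\xi}\equiv_{P(i)}a_{i,0}$.

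Let $p$ be the average of the column $\langle a_{i,0}\mid i<\nu\rangle$. By \eqref{widen} and Lemma \ref{recognize}(3), applied to $P(\theta^*+-)$, every column has average $p$. Given a $\chi$-tuple $c$, there is therefore a row all of whose entries realize $p\rest c$. By \eqref{row},
\[
a'\models p\rest c\quad\text{implies}\quad\tp(a'c)=s(c).
\]
This gives (ii). It also shows that every conjugate of $p$ over $M_0$ agrees with $p$ on sets of size $\leq\theta^*$. So (i) follows from Lemma \ref{recognize}(4).
\end{proof}

We write $\av(a/M)$ for this average. By uniqueness, it depends only on the types of $a$ over the subsets of $M$ of size $\leq\theta^*$, and its restriction to a subtuple $a'$ of $a$ is $\av(a'/M)$.

The last lemma of this section says that interleaved copies of a linear order look like consecutive copies.

\begin{lemma}\label{interleave}
Let $\Phi$ be a linear blueprint, $X$ a linear order and $\nu$ an ordinal. The sequence $\langle\Phi(X\times\{i\})\mid i<\nu\rangle$ in $\Phi(X\times\nu)$ has the same Galois type as the sequence $\langle\Phi(\{i\}\times X)\mid i<\nu\rangle$ in $\Phi(\nu\times X)$.
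\end{lemma}

\begin{proof}
By extraction it suffices to treat the case where $X$ is a large ordinal. On $P=X\times\nu$ let $<_0$ be the lexicographic order, and let $<_1$ be the order copied from $\nu\times X$. Let $P_\beta$ consist of the first $\beta$ points under $<_0$, and let $E_{\beta,i}=P_\beta\cap(X\times\{i\})$. For $k=0,1$ define linear blueprints
\[
Q^k_\beta(Y)=\Phi((P_\beta,<_k)+Y).
\]
We build linear blueprints $\Theta_\beta$ and natural embeddings $f^k_\beta:Q_\beta^k\to\Theta_\beta$, increasing and continuous in $\beta$, such that $f^0_\beta$ and $f^1_\beta$ agree on each $\Phi(E_{\beta,i}+-)$. Evaluating the last stage at $Y=\emptyset$ proves the lemma.

Begin with $\Theta_0=\Phi$. Suppose that the next point $z$ lies in $X\times\{i\}$, and put $E=E_{\beta,i}$. In both orders, $z$ is above $E$. Let $Y_0$ be a large cardinal, let $L=(Y_0)^*$, and place $\Theta_\beta(L+Y_0)$. The maps $f^0_\beta$ and $f^1_\beta$ agree on the long EM sequence
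\[
\langle\Phi(E+\{l\}+Y_0)\mid l\in L\rangle .
\]
Let $p$ be the average of its image.

Extend $f^k_\beta$ to a placement of $Q^k_{\beta+1}(L+Y_0)$. Widening $z$ shows that the image of $\Phi(E+\{z\}+Y_0)$ realizes $p$ over the image of $Q^k_\beta(L+Y_0)$. So we may choose the two extensions to send this tuple to the same realization of $p\rest\Theta_\beta(L+Y_0)$. Extract along $Y_0$, retaining $\Theta_\beta$ and the two extensions. This gives stage $\beta+1$.
\end{proof}

\section{Union of Saturated Models: Countable Chains}\label{sec:trees}

\begin{definition}
A \emph{branching blueprint} is a blueprint $F$ on $\omega$-trees, together with a tuple $a$ and an element $b$ in its value at the one-point tree, such that:
\begin{enumerate}
\item[(T1)] for each entry $z$ of $a$ there is $k<\omega$ with $z_x=z_y$ whenever $\Delta(x,y)\geq k$;
\item[(T2)] if $t\cup\{x\}$ is a finite $\omega$-tree and $x\notin t$, then no $c\in F(t)$ satisfies $ca_x\equiv ba$.
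\end{enumerate}
\end{definition}

Lemma \ref{extract} applies only to trees of finite height. Also, a Galois type over a whole branch need not be determined by its restrictions to the initial segments of the branch. For these reasons the next construction works with whole branches from the start, and adds the levels at which they may split one at a time.

\begin{theorem}\label{tree}
Suppose that $\K$ does not have the order property. Let $\langle M_n\mid n<\omega\rangle$ be an increasing chain of $h^6(\theta)$-saturated models whose union is not $\theta^+$-saturated. Then there is a branching blueprint $F$ of size $\leq\theta$ which also satisfies:
\begin{enumerate}
\item[(T3)] if $X$ is a fan of order type $\theta^*$ and $F(X)$ is placed, then no $c\in\C$ satisfies $ca_x\equiv ba$ for all $x\in X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a $\theta$-tuple $a$ in $\bigcup_nM_n$ and an element $b$ such that the union omits $\tp(b/a)$. Put $d=ab$ and $p_n=\av(d/M_n)$. Let $H_n$ be a linear blueprint of size $\leq\theta$, with a copy of $d$ in $H_n(1)$, that produces an EM sequence with average $p_n$. Call a sequence a \emph{$p_n$-sequence} if it is $\langle d_i\mid i\in I\rangle$ in some placement of $H_n(I)$. By Lemma \ref{recognize}(2), every long EM sequence with average $p_n$ is a $p_n$-sequence.

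For $n\geq1$ we construct a blueprint $F_n$ of size $\leq\theta$ on $n$-trees, with a copy of $d$ in its value at one point, so that:
\begin{itemize}
\item $F_n\leq F_{n+1}$ on $n$-trees, by an embedding that preserves $d$;
\item in $F_n$, every well-ordered fan of level $n-1$ carries a $p_{n-1}$-sequence.
\end{itemize}
Take $F_1=H_0$. Suppose that $F_n$ is given. Put $\Lambda=h(\theta)$, and call fans of level $n-1$ \emph{top fans}.

\emph{Step 1: attaching a row to each point.} Let $\mathbf d=\langle d^l\mid l<\Lambda\rangle$ be a $p_n$-sequence all of whose terms realize $p_n\rest M_n$. Then $\av(d^l/M_{n-1})=p_{n-1}$ for each $l$. Since $M_{n-1}$ is $h^5(\Lambda)$-saturated, $\av(\mathbf d/M_{n-1})$ exists. Let $H$ be a linear blueprint of size $\Lambda$ that produces it.

In any placement of $H(\Lambda^*)$, each row $\mathbf d_i$ is a $p_n$-sequence. The columns $\langle d^l_i\mid i<\Lambda^*\rangle$ are $p_{n-1}$-sequences, and they all have the same average.

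Place $F_n({}^n(\Lambda^*))$. For each maximal top fan $X$, place $H(X)$ so that $d^0_x=d_x$ for all $x\in X$. Extract, retaining all of these models. We obtain a blueprint $G_0\geq F_n$ of size $\Lambda$ on $n$-trees, such that $H\leq G_0$ on top fans and $d^0_x=d_x$. Regard $F_n$ and $G_0$ as blueprints on $\Lambda$-colored trees that ignore the colors.

\emph{Step 2: moving along the rows, one color at a time.} We build an increasing continuous chain $\langle G_\xi\mid\xi\leq\Lambda\rangle$ of blueprints of size $\Lambda$ on $\Lambda$-colored $n$-trees. For each $s:\Lambda\to\Lambda$ that is zero from $\xi$ on, we also build a natural embedding $f_s:F_n\to G_\xi$, which is kept at later stages. We require:
\begin{enumerate}
\item[(i)] $f_s(d_x)=d_x^{\,s(\col x)}$;
\item[(ii)] the restriction of $f_s$ to $F_n(t)$ depends only on the values of $s$ at the colors occurring in $t$.
\end{enumerate}
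Stage $0$ is Step 1. At limit stages we take unions, and (ii) tells us how to define the new $f_s$.

Given stage $\xi$, place $G_\xi(B)$ for $B={}^n(\Lambda^*)\times\Lambda$. Let $B_\xi$ be the set of points of color $\xi$, and let $C=G_\xi(B\setminus B_\xi)$. For a maximal top fan $X$, let $q_X$ be the common average of the columns over $X$. It is invariant over $C$, because the columns over $X\setminus B_\xi$ are still long. For $x\in X$, widening $x$ inside $X$ shows that every $d^l_x$ realizes $q_X$ over $G_\xi(B\setminus\{x\})$.

Apply Lemma \ref{chains} to the continuous chain of models
\[
G_\xi\bigl(B\setminus\{y\in B_\xi\mid y\geq x\}\bigr)\qquad(x\in B_\xi).
\]
For each $l<\Lambda$ it gives an automorphism $g_l$ over $C$ with $g_l(d^0_x)=d^l_x$ for all $x\in B_\xi$. Take $g_0=\id$.

Let $s$ be zero from $\xi+1$ on, and let $s'$ be $s$ with its value at $\xi$ reset to $0$. Define $f_s=g_{s(\xi)}\circ f_{s'}$ on $F_n(B)$. Since each $g_l$ fixes $C$, conditions (i) and (ii) hold. By (ii), these maps have at most $\Lambda$ different restrictions to $F_n(t)$ for each finite $t$. So we can extract $G_{\xi+1}$, retaining $G_\xi$ and all the $f_s$.

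\emph{Step 3: adding the new level.} Give the points of ${}^n\Lambda$ pairwise distinct colors, and place $G_\Lambda({}^n\Lambda)$. To the point $x^\frown l$ of ${}^{n+1}\Lambda$ assign the tuple $d^l_x$.

Let $t\subseteq{}^{n+1}\Lambda$ be finite, and suppose that $\Delta$ does not take the value $n$ on $t$. Then $t$ is an $n$-tree, isomorphic to its projection to ${}^n\Lambda$. As the colors are distinct, there is an $s$ with $s(\col x)=l$ for all $x^\frown l\in t$. Place $F_n(t)$ by means of $f_s$. By (ii), these placements do not depend on the choice of $s$, and they cohere as $t$ varies. By (i), they send the copy of $d$ at $x^\frown l$ to $d^l_x$.

Each row $\mathbf d_x$ is a $p_n$-sequence, so we can also place a copy of $H_n(\Lambda)$ on it. Extract from ${}^{n+1}\Lambda$, retaining both kinds of placement. This gives $F_{n+1}$.

\emph{Step 4: the limit.} A finite $\omega$-tree $t$ is an $n$-tree for all large $n$. Let $F(t)$ be the direct limit of the $F_n(t)$. In $F$, each well-ordered fan of level $n$ carries a $p_n$-sequence.

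If an entry $z$ of $a$ lies in $M_k$ and $n\geq k$, then $p_n\rest\{z\}$ says that this coordinate equals $z$. So this coordinate is constant along $p_n$-sequences, which gives (T1).

Suppose that $c$ violates (T3) on a fan of level $n$. After applying an automorphism, we may assume that the sequence on this fan has average $p_n$. Let $p$ be the restriction of $p_n$ to the coordinates of $a$. By Lemma \ref{average}, $ca'\equiv ba$ whenever $a'\models p\rest c$.

The average $p$ is invariant over some $M'\preceq_\K M_n$ of size $<h^6(\theta)$. Choose $c'\in M_n$ with $c'\equiv_{M'}c$. Then $c'a'\equiv ba$ whenever $a'\models p\rest c'$. But $a$ itself realizes $p\rest c'$. So $c'$ realizes $\tp(b/a)$, a contradiction. This proves (T3).

Finally, suppose that $c\in F(t)$ violates (T2) at $x$. Replace $x$ by a fan of order type $\theta^*$ whose level exceeds every $\Delta(x,y)$ with $y\in t$. Then $c$ violates (T3) on this fan.
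\end{proof}

\section{Saturated Ehrenfeucht--Mostowski Models}\label{sec:structure}

\begin{definition}\label{bep}
$\K$ has the \emph{blueprint extension property} if for every linear blueprint $\Phi$, every linear order $I$, and every type $q$ of an element over $\Phi(I)$, there is $\Psi\geq\Phi$ such that $\Psi(I)$ realizes $q$.
\end{definition}

\begin{proposition}\label{countable unions}
Suppose that $\K$ has the blueprint extension property. Then $\K$ does not have the order property, and the union of any increasing $\omega$-chain of $h^6(\theta)$-saturated models is $\theta^+$-saturated.
\end{proposition}

\begin{proof}
Suppose that $\Phi,a,c$ witness the order property. By Proposition \ref{one variable} we may take $c$ to be an element. Let $I$ be $\omega$ followed by its reverse, and let $*$ fill the middle cut. The type of $c_*$ over $\Phi(I)$ is realized by some $c'\in\Psi(u)$, where $\Psi\geq\Phi$ and $u\subseteq I$ is finite. Choose $x<*<y$ in $I$ lying in the same cut of $u$. Then $a_xc'\equiv a_yc'$, a contradiction.

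If the second assertion fails, take $F$ from Theorem \ref{tree}. Let $B(I)$ be the tree of $\omega$-sequences from $I+\{\infty\}$ that are eventually $\infty$. Then $\Phi(I)=F(B(I))$ is a linear blueprint. Let $\eta=\langle0,1,2,\dots\rangle$. By (T1), $a_\eta$ lies in $\Phi(\omega)$. So there are $\Psi\geq\Phi$, $n<\omega$ and $c\in\Psi(n)$ with $ca_\eta\equiv ba$.

For $j<\theta^*$ define $g_j:\omega\to\omega\times\theta^*$ by $g_j(k)=(k,0)$ for $k<n$ and $g_j(k)=(k,j)$ for $k\geq n$. The maps $\Psi(g_j)$ all send $c$ to the same element, and $\Psi(g_j)$ sends $a_\eta$ to $a_{g_j\circ\eta}$. The sequences $g_j\circ\eta$ form a fan, which contradicts (T3).
\end{proof}

\begin{proposition}\label{lift}
If $\K$ has the blueprint extension property, then so does $\Kb$.
\end{proposition}

\begin{proof}
First, any extension $N$ of a model $\Phi(I)$ embeds over $\Phi(I)$ into $\Psi(I)$ for some $\Psi\geq\Phi$. To see this, let $\lambda\geq\|N\|$. Amalgamate blueprints to build a chain $\langle\Phi_\alpha\mid\alpha<\lambda^+\rangle$, starting from $\Phi$, in which $\Phi_{\alpha+1}(I)$ realizes all types over $\Phi_\alpha(I)$. If $\Psi$ is the union, then $\Psi(I)$ is $\lambda^+$-saturated.

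Now let $G$ be a linear blueprint for $\Kb$. We write its value at $J$ as $G(J,-)$. Fix $J$ and an extension $\Theta\geq G(J,-)$ in $\Kb$. Let $\theta$ bound $|J|$ and the sizes of $G$ and $\Theta$, and put $\Lambda=h(\theta)$. By the first paragraph there is a linear blueprint $\Psi\geq G(-,\Lambda)$ such that $\Theta(\Lambda)$ embeds in $\Psi(J)$ over $G(J,\Lambda)$.

For finite $t\subseteq\Lambda$ choose $\Psi_t\leq\Psi$ of size $\leq\theta$, increasing in $t$, such that $G(-,t)\leq\Psi_t$ and $\Theta(t)\subseteq\Psi_t(J)$. The latter inclusion can be recorded by $\theta$ unary predicates on $\Psi_t$. For $z\in\Theta(t)$ and finite $u\subseteq J$, use the set of elements of $\Psi_t(|u|)$ whose copy in $\Psi_t(u)$ is $z$.

Apply Lemma \ref{extract} \emph{in the class $\Kb$} to the system of the $\Psi_t$, retaining both inclusions. We obtain $G'\geq G$ and a natural embedding $\Theta\to G'(J,-)$ over $G(J,-)$. So $G'(J,-)$ realizes every type over $G(J,-)$ that $\Theta$ realizes.
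\end{proof}

Recall that $\kappa=\sup_nh^n(\LS(\K))$. In the next lemma, the countable cofinality of $\kappa$ turns agreement on small sets into equality of Galois types.

\begin{lemma}\label{exact}
Suppose that $\K$ does not have the order property and that $M$ is a $\kappa$-saturated model of size $\kappa$. Then every element $b$ realizes $\av(b/M)\rest M$.
\end{lemma}

\begin{proof}
Choose an increasing chain $\langle N_n\mid n<\omega\rangle$ of models of size $<\kappa$, with $b\in N_0$ and $M\subseteq N=\bigcup_nN_n$. The averages $p_n=\av(N_n/M)$ cohere under restriction. So there are increasing $\K$-embeddings $f_n:N_n\to\C$ with $f_n[N_n]\models p_n\rest M$. By Proposition \ref{canonical}(ii), $f_n$ fixes $N_n\cap M$. The union of the $f_n$ is a $\K$-embedding of $N$ that fixes $M$ and sends $b$ to a realization of $\av(b/M)\rest M$.
\end{proof}

\begin{theorem}\label{structure}
Suppose that $\K$ has the blueprint extension property. Then there is a linear blueprint $\Phi$ of size $\kappa$ such that $\Phi(I)$ is a saturated model of cardinality $|I|$ whenever $|I|\geq\kappa$. Conditions (a)--(e) of Theorem \ref{main} hold for every $\mu>\kappa$.
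\end{theorem}

\begin{proof}
Put $\kappa_n=h^n(\LS(\K))$. In $\Kb$ take an increasing chain whose $n$th member is $\kappa_n^+$-saturated and has size $2^{\kappa_n}$, and let $\Phi$ be its union. By Propositions \ref{lift} and \ref{countable unions}, $\Kb$ does not have the order property, and $\Phi$ is $\kappa$-saturated in $\Kb$.

We claim that for every linear order $I\cup\{j_0\}$ with $j_0\notin I$, each type $q$ over $\Phi(I)$ is realized in $\Phi(I\cup\{j_0\})$.

By hypothesis, $q$ is realized in $\Psi(I)$ for some $\Psi\geq\Phi$. The realization is the copy $b_u\in\Psi(u)$ of some $b\in\Psi(n)$, where $u\subseteq I$ has $n$ elements.

Work in the monster model of $\Kb$. By Lemma \ref{exact}, $b$ realizes $p\rest\Phi$, where $p=\av(b/\Phi)$. The average $p$ is invariant over some $\Phi_0\leq\Phi$ of size $<\kappa$. Lemma \ref{recognize}(1) gives a linear blueprint $G$ for $\Kb$, of size $<\kappa$, with $\Phi_0\leq G(\emptyset,-)$, and an element $b'\in G(1,n)$ that produces $p$. By invariance, for any long enough well-order $J$ and \emph{any} placement of $G(J,-)$ over $\Phi_0$, the sequence $\langle b'_j\mid j\in J\rangle$ has average $p$.

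The diagonal $D(X)=G(X,X)$ is a linear blueprint of size $<\kappa$ that extends $\Phi_0$. By saturation we may assume that $D\leq\Phi$ over $\Phi_0$. The maps
\[
G(J,X)\to G(X+J,X+J)=D(X+J)\to\Phi(X+J)
\]
embed $G(J,-)$ in $\Phi(-+J)$ over $\Phi_0$. Under this embedding the $b'_j$ are the copies in $\Phi(n+\{j\})$ of a single element of $\Phi(n+1)$. So they all have the same type over $\Phi$ in $\Kb$. For $J$ long enough, that type is $p\rest\Phi$. Hence $\Psi$ and $\Phi(-+J)$ can be amalgamated over $\Phi$ with $b=b'_j$. Evaluating at $I$, we see that the copy $b'_{j,u}\in G(\{j\},u)\subseteq\Phi(u+\{j\})$ realizes $q$.

This proves the claim when the new point lies above $I$. In general, replace $j_0$ by a long well-ordered interval $J_0$ containing it. In $\Phi((I\cup J_0)+J)$, the elements $b'_{j,u}$, for $j\in J_0+J$, form an EM sequence for the blueprint $G(-,u)$. Their type over $\Phi(I)$ is constant on $J_0$ and equals $q$ on $J$. By Lemma \ref{converge}, the element $b'_{j_0,u}\in\Phi(u\cup\{j_0\})$ realizes $q$. The claim follows.

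If $|I|\geq\kappa$, any submodel of $\Phi(I)$ of size $<|I|$ lies in $\Phi(I_0)$ for a proper subset $I_0$ of $I$. So $\Phi(I)$ is $|I|$-saturated, and it has cardinality $|I|$.

To obtain a template in the usual sense, embed in $\Phi$ the blueprint given by any template of size $\LS(\K)$. This provides a skeleton. Then add an $n$-ary function symbol for each element of $\Phi(n)$. This proves (e).

Fact \ref{facts}(1), applied to $\K_{\geq\kappa}$, gives superstability in every $\mu\geq\kappa$. Fact \ref{facts}(2) and (3) give (b) and (c), and they give (d) for successor $\mu>\kappa$. Condition (d) for limit $\mu$ follows from the successor case.
\end{proof}

\section{Failure of Superstability}\label{sec:failure}

Let $\Phi$ be a linear blueprint, $I$ a linear order and $L$ an ordinal. Suppose that $\Phi(I\times L)$ has been placed, and let $b\in\C$. For $e:I\to L$, let $\Phi[e]$ be the image of $\Phi(I)$ under the map induced by $y\mapsto(y,e(y))$, and put
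\[
r(e)=\tp(b\,\Phi[e]).
\]
We may view $r(e)$ as a type over $\Phi(I)$. Call $Z\subseteq I$ a \emph{support} if $r(e)$ depends only on $e\rest Z$.

The supports form a filter, possibly improper. Indeed, if $e$ and $e'$ agree on $Z\cap Z'$, then some function agrees with $e$ on $Z$ and with $e'$ on $Z'$.

\begin{lemma}\label{no finite support}
Suppose that $\K$ has neither the order property nor the blueprint extension property. Then $\Phi,I,L,b$ can be chosen so that no finite set is a support.
\end{lemma}

\begin{proof}
Let $q=\tp(b/\Phi(I))$ witness the failure of the blueprint extension property. Let $\theta$ bound $|I|$ and the size of $\Phi$, and let $L=h(\theta)^+$. Place $\Phi(I\times L)$ so that $r(0)=q$ for the constant function $0$. Suppose that $u=\{y_1<\dots<y_n\}$ is a support.

Define a linear blueprint
\[
\Phi'(X)=\Phi(X+\{y_1\}+X+\dots+\{y_n\}+X).
\]
Each $n$-element subset $v$ of a linear order $X$ gives an embedding $\iota_v:\Phi(X)\to\Phi'(X)$. It sends $v$ to $u$, and the $k$th interval of $X\setminus v$ into the $k$th copy of $X$. For a copy $I'$ of $I$, let $d(I')$ be the copy of $\iota_u[\Phi(I)]$ in $\Phi'(I')$.

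For $i<L$, let $e_i$ be $0$ on $u$ and $i$ elsewhere. Then $r(e_i)=q$. The sequence $\langle\Phi[e_i]\mid i<L\rangle$ has the type of $\langle d(I\times\{i\})\mid i<L\rangle$. By Lemma \ref{interleave}, it also has the type of $\langle d(\{i\}\times I)\mid i<L\rangle$. So we can place $\Phi'(L\times I)$ in such a way that $b$ realizes the copy of $q$ over every $d(\{i\}\times I)$.

Extend this placement to $\Phi'(L\times I+\Lambda)$, with $\Lambda$ large. Extract along $\Lambda$, retaining $b$ and $\Phi'(L\times I+-)$. We obtain $\Theta\geq\Phi'(L\times I+-)\geq\Phi'$ with $b\in\Theta(\emptyset)$. In $\Theta(L\times I)$, the $L+L$ consecutive copies of $d(I)$ form an EM sequence. The type of $b$ over its terms is $q$ on the first half and constant on the second half. By Lemma \ref{converge} it is $q$ throughout. Thus $b$ realizes $q$ over the image of
\[
\Phi(I)\xrightarrow{\ \iota_u\ }\Phi'(I)\longrightarrow\Theta(I).
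\]

Finally, take a larger ordinal $\Lambda$ and place $\Phi(\Lambda)$. For each $n$-element $v\subseteq\Lambda$, place a copy of $\Theta(\Lambda)$ over $\Phi(\Lambda)$ along $\iota_v$. Extract, retaining in $N_t$ the model $\Phi(t)$ and, for each $v\subseteq t$, the $v$th copy of $\Theta(t)$. We get $\Psi\geq\Phi$ such that $\Psi(I)$ contains a copy of $\Theta(I)$ attached along $\iota_u$. So $\Psi(I)$ realizes $q$, a contradiction.
\end{proof}

The second part of the next lemma is the only place where we exclude measurable cardinals. The argument resembles \L o\'s's theorem on slender groups.

\begin{lemma}\label{levels}
Suppose that no finite set is a support. Then there are an infinite regular $\rho\leq|I|$ and a map $\pi:I\to\rho$ such that none of the sets $Z_i=\{y\mid\pi(y)<i\}$, for $i<\rho$, is a support. If no measurable cardinal is $\leq\LS(\K)$, we can take $\rho=\omega$.
\end{lemma}

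\begin{proof}
Let $Z$ be a support of least cardinality, and let $\rho=\cf|Z|$. Choose $\pi$ so that $|Z_i\cap Z|<|Z|$ for all $i$. Since supports are closed under intersection, no $Z_i$ is a support.

Suppose that $\rho=\omega$ is impossible. Then every increasing $\omega$-sequence of sets with union $I$ has a member in the filter $D$ of supports. There cannot be disjoint $D$-positive sets $Y_n$ for $n<\omega$, because the sets $I\setminus\bigcup_{m\geq n}Y_m$ would contradict this.

So the Boolean algebra $\mathcal P(I)/D$ is finite. Hence there are a partition $I=Y_1\cup\dots\cup Y_k$ and ultrafilters $U_m\ni Y_m$ with $D=U_1\cap\dots\cap U_k$. Our assumption makes each $U_m$ countably complete. As $D$ has no finite member, one of them, say $U_1$, is nonprincipal. Its completeness $\delta$ is a measurable cardinal. We show that $\delta\leq\LS(\K)$.

Since $I\setminus Y_1\notin D$, there are $e$ and $e'$ that agree off $Y_1$ and satisfy $r(e)\neq r(e')$. Write $Y_1$ as an increasing union of sets $W_i\notin U_1$, for $i<\delta$. Let $e_i$ agree with $e'$ on $W_i$ and with $e$ elsewhere. Since $I\setminus W_i\in D$, we have $r(e_i)=r(e)$. Therefore $r(e)$ and $r(e')$ agree on each $\Phi((I\setminus Y_1)\cup W_i)$. These models form a chain of length $\delta$ with union $\Phi(I)$. By Fact \ref{facts}(4), $\delta\leq\LS(\K)$.
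\end{proof}

\begin{theorem}\label{failure}
Suppose that $\K$ does not have the blueprint extension property. Then there are $\theta$ and an infinite regular $\rho\leq\theta$ such that:
\begin{enumerate}
\item $\K$ is unstable in a proper class of cardinals.
\item $\K$ is not $\mu$-superstable for any $\mu\geq\theta^*$.
\item Let $\mu\geq\theta^*$, and let $M\mapsto\widehat M$ assign to each model in $\K_\mu$ an extension in $\K_\mu$. There is an increasing chain $\langle M_i\mid i<\rho\rangle$ in $\K_\mu$, with $\widehat{M_i}\preceq_\K M_{i+1}$, whose union is not $\theta^+$-saturated.
\end{enumerate}
If no measurable cardinal is $\leq\LS(\K)$, we can take $\rho=\omega$.
\end{theorem}

\begin{proof}
\emph{Case 1: $\K$ has the order property.} By Proposition \ref{one variable}, choose witnesses $\Phi,a,c$ with $c$ an element. Let $\theta$ be the size of $\Phi$ and let $\rho=\omega$.

For $\mu\geq\theta$, take a linear order $J$ of size $>\mu$ with a dense subset $J_0$ of size $\mu$. The elements $c_j$, for $j\in J$, have distinct types over $\Phi(J_0)$. So $\K$ is unstable in $\mu$, which gives (1) and (2).

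For (3), place $\Phi(J)$ for a $(2^\mu)^+$-saturated dense linear order $J$. Given $M_n$, count types to choose $x_n<y_n$, inside the previous interval, with $a_{x_n}\equiv_{M_n}a_{y_n}$. Let $M_{n+1}$ contain $\widehat{M_n}$ and these two tuples. If $z$ lies in all the intervals, then the union of the chain omits the type of $c_z$ over $\bigcup_na_{x_n}a_{y_n}$.

\emph{Case 2: $\K$ does not have the order property.} Take $\Phi,I,L,b,\rho,\pi$ from Lemmas \ref{no finite support} and \ref{levels}. Let $\theta$ bound $|I|$, $L$ and the size of $\Phi$, and let $a$ enumerate $\Phi(I\times L)$. For a cardinal $\lambda$, let $J_\lambda$ be the ordered sum over $y\in I$ of the orders $({}^{\pi(y)+1}\lambda)\times L$, and place $\Phi(J_\lambda)$. For $\eta\in{}^\rho\lambda$ define
\[
f_\eta:I\times L\to J_\lambda,\qquad f_\eta(y,l)=(y,\ \eta\rest(\pi(y)+1),\ l),
\]
and let $a_\eta=\Phi(f_\eta)(a)$. Each entry of $a_\eta$ is determined by a proper initial segment of $\eta$. We claim:
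\begin{quote}
$(*)$ If $\eta_j$, for $j<\theta^*$, agree below $i$ and are pairwise different at $i$, then no $c\in\C$ satisfies $ca_{\eta_j}\equiv ba$ for all $j$.
\end{quote}

We may assume that $\eta_j(i)$ increases with $j$. Choose $e$ and $e'$ that agree on $Z_i$ and satisfy $r(e)\neq r(e')$. Define $g_j(y)=f_{\eta_j}(y,e(y))$ for even $j$, and $g_j(y)=f_{\eta_j}(y,e'(y))$ for odd $j$. For $y\in Z_i$, the point $g_j(y)$ does not depend on $j$. For the other $y$, it increases with $j$ inside the $y$th summand. So the images of $\Phi(I)$ under the maps $\Phi(g_j)$ form an EM sequence. Its type over $c$ would alternate, contrary to Lemma \ref{converge}. This proves $(*)$.

For (1), let $\lambda>\theta^*$ be a strong limit cardinal of cofinality $\rho$. Then $|J_\lambda|=\lambda<\lambda^\rho$. If $\K$ were stable in $\lambda$, a single $c$ would satisfy $ca_\eta\equiv ba$ for $\lambda^+$ many $\eta$. But by $(*)$, at most $(\theta^*)^\rho<\lambda$ sequences $\eta$ can do so.

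For (3), let $\lambda=(2^\mu)^+$. We choose $M_i$ and $\eta(i)$ by recursion on $i<\rho$. Let $M_i\in\K_\mu$ contain all the earlier $\widehat{M_j}$, and all the entries of $a_\eta$ that are determined by $\eta\rest i$. For each type $p$ over $\widehat{M_i}$, consider the set
\[
V_p=\{\nu(i)\mid\nu\in{}^\rho\lambda,\ \nu\rest i=\eta\rest i,\ a_\nu\models p\}.
\]
There are at most $2^\mu$ such types. So we can choose $\eta(i)$ outside every $V_p$ of size $<\theta^*$.

At the end, $a_\eta$ lies in $M=\bigcup_iM_i$. By $(*)$ and the choice of $\eta(i)$, for each $i$ there is a family $\langle a^j\mid j<\theta^*\rangle$ of conjugates of $a_\eta$ over $\widehat{M_i}$ such that no $c$ satisfies $ca^j\equiv ba$ for all $j$. Choose $b'$ with $b'a_\eta\equiv ba$. No element of any $\widehat{M_i}$ can realize $\tp(b'/a_\eta)$. This proves (3).

For (2), suppose that $\K$ is $\mu$-superstable. Carry out the construction with each $\widehat{M_i}$ a limit model over $M_i$. Then $\tp(b'/M)$ does not $\mu$-split over some $\widehat{M_i}$. Take the family $\langle a^j\rangle_j$ for this $i$, and automorphisms $k_j$ over $\widehat{M_i}$ with $k_j(a_\eta)=a^j$. Since $M$ is universal over $\widehat{M_i}$, some automorphism $g$ over $\widehat{M_i}$ maps every $k_j[M]$ into $M$. Non-splitting, applied to $g\circ k_j\rest M$, gives $b'g(a^j)\equiv b'a_\eta\equiv ba$ for all $j$. So $c=g^{-1}(b')$ contradicts the choice of the family.
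\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\K$ has the blueprint extension property. By Theorem \ref{structure}, (a)--(e) hold for every $\mu>\kappa$. In particular, $\K$ is stable in each such $\mu$, and the saturated model of size $\mu$ is a superlimit.

Otherwise, take $\theta$ and $\rho$ from Theorem \ref{failure}, and let $\mu>\theta^*+\kappa$. Then (a) and (b) fail. So does (e), which by Fact \ref{facts}(1) would give superstability in $\theta^*+\kappa$.

If $\K$ is $\mu$-stable, apply Theorem \ref{failure}(3) with $\widehat M$ universal over $M$. This gives a $(\mu,\rho)$-limit model that is not $\theta^+$-saturated. A $(\mu,\theta^+)$-limit model is $\theta^+$-saturated, so (c) fails. To see that (d) fails, apply Theorem \ref{failure}(3) in the cardinal $2^\mu$, with each $\widehat M$ being $\mu$-saturated.

Stability on a tail fails by Theorem \ref{failure}(1). Finally, suppose that $\mu=\mu^\theta$ and that there is a superlimit in $\mu$. Build a chain of $\theta^+$ copies of it, each realizing all types over subsets of size $\theta$ of the earlier ones. This shows that the superlimit is $\theta^+$-saturated. Now Theorem \ref{failure}(3), with each $\widehat M$ a copy of the superlimit, gives a contradiction.
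\end{proof}

\section{Many Models}\label{sec:many}

We code stationary sets by ladder systems, as in \cite[Chapter VIII]{Sh90}. Since we have no formulas, our invariant is a relative saturation property. To control it we add a reserve of branches above every node.

\begin{proposition}\label{coding}
If there is a branching blueprint $F$ of size $\theta$, then $\K$ has $2^\lambda$ non-isomorphic models of cardinality $\lambda$ for every regular $\lambda>2^\theta$.
\end{proposition}

\begin{proof}
Say that $M$ is \emph{closed} in $N$ if, for every $A\subseteq M$ of size $\leq\theta$, the type over $A$ of each element of $N$ is realized in $M$.

Let $R$ be $\theta^+$ with its order reversed. For each $\delta<\lambda$ of cofinality $\omega$, fix an increasing cofinal sequence $\eta_\delta\in{}^\omega\delta$. For a stationary set $S$ of such ordinals and for $\delta\leq\lambda$, define a subtree of ${}^\omega(\lambda+R)$ by
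\[
B^S_\delta=\{\eta_\gamma\mid\gamma\in S\cap\delta\}\cup\{\nu^\frown w\mid\nu\in{}^{<\omega}\delta,\ w\in{}^\omega R\}.
\]
Let $M^S_\delta=F(B^S_\delta)$. The models $M^S_\delta$, for $\delta<\lambda$, have size $<\lambda$ and form a continuous chain with union $M^S=M^S_\lambda$. We show that, for limit $\delta<\lambda$,
\begin{equation}\label{invariant}
M^S_\delta\text{ is closed in }M^S\iff\delta\notin S .
\end{equation}

If $\delta\in S$, then $a_{\eta_\delta}$ lies in $M^S_\delta$ by (T1). By (T2), $M^S_\delta$ omits the type of $b_{\eta_\delta}$ over it.

Now let $\delta\notin S$, let $c\in M^S$, and let $A\subseteq M^S_\delta$ have size $\leq\theta$. Choose $X\subseteq B^S_\delta$ of size $\leq\theta$ and a finite $t\subseteq B^S_\lambda\setminus B^S_\delta$, with $A\subseteq F(X)$ and $c\in F(X\cup t)$. It suffices to embed $X\cup t$ in $B^S_\delta$ over $X$.

Each $\eta\in t$ has a first place $k_\eta$ at which its value is not in $\delta$, and that value lies in $[\delta,\lambda)$. Here we use $\delta\notin S$. Choose $m$ above all the $k_\eta$ and all the values of $\Delta$ on $t$. Let $g$ be an increasing map from the finite set $\{\eta(k)\mid\eta\in t,\ k_\eta\leq k\leq m\}$ into $R$, with range below every element of $R$ that occurs in a member of $X$.

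Send $\eta\in t$ to a sequence that agrees with $\eta$ below $k_\eta$, agrees with $g\circ\eta$ on $[k_\eta,m]$, and continues in $R$. This sequence lies in $B^S_\delta$. Both $\eta(k_\eta)$ and $g(\eta(k_\eta))$ lie above all ordinals less than $\delta$, and below all elements of $R$ that occur in $X$. Together with the choice of $g$ and $m$, this shows that the map preserves the order and $\Delta$ on $X\cup t$. This proves \eqref{invariant}.

Since $S$ is unbounded, \eqref{invariant} shows that the chain does not stabilize. So $\|M^S\|=\lambda$. An isomorphism $M^S\cong M^{S'}$ maps $M^S_\delta$ onto $M^{S'}_\delta$ for a club of $\delta$, and then $S\mathbin{\triangle}S'$ is nonstationary. Split the ordinals of cofinality $\omega$ below $\lambda$ into $\lambda$ disjoint stationary sets. The nonempty unions of these sets give $2^\lambda$ non-isomorphic models.
\end{proof}

\begin{proof}[Proof of Theorem \ref{many}]
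By Theorem \ref{structure}, the blueprint extension property fails. By Proposition \ref{coding}, it is enough to find a branching blueprint.

Suppose that $\K$ does not have the order property. Theorem \ref{failure}(3), with $\rho=\omega$, gives an $\omega$-chain of $h^6(\theta)$-saturated models whose union is not $\theta^+$-saturated. So Theorem \ref{tree} applies.

Suppose that $\K$ has the order property. Take witnesses $\Phi,a,c$ with $c$ an element. In an $\omega$-tree $B$, the \emph{$k$-cone} of $x$ consists of $x$ and all $y$ with $\Delta(x,y)\geq k$. It is convex. Let $J(B)$ be the linear order obtained from $B$ by enclosing each $k$-cone, for each $k$, between two new points. These pairs are nested like brackets. If $l_{x,k}$ and $r_{x,k}$ enclose the $k$-cone of $x$, then
\[
l_{x,k}<l_{x,k+1}<x<r_{x,k+1}<r_{x,k}.
\]

Put $F(B)=\Phi(J(B))$. At the point $x$, distinguish the element $c_x$ and the tuple $\langle a_{l_{x,k}}a_{r_{x,k}}\mid k<\omega\rangle$. Condition (T1) is clear. For (T2), let $t$ be finite with $x\notin t$. For large $k$, the points $l_{x,k}$ and $r_{x,k}$ lie in the same cut of $J(t)$. So $a_{l_{x,k}}$ and $a_{r_{x,k}}$ have the same type over any element of $F(t)$, whereas they have different types over $c_x$.
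\end{proof}

\section{Concluding Remarks}

By Theorem \ref{main}, the dividing line proposed in \cite{Va-union} eventually coincides with those given by superlimits and by solvability, for every AEC with a monster model. It is a statement about large cardinals only. Classes such as the Hart--Shelah examples \cite{HS}, which behave well only in small cardinals, show that some threshold is needed.

Several questions remain. We do not know whether the hypothesis on measurable cardinals can be removed from Theorem \ref{many}. It holds whenever $\LS(\K)$ is below the first measurable cardinal, and in particular for classes axiomatized in $L_{\omega_1,\omega}$. Without it, Lemma \ref{levels} may give only an uncountable $\rho$, and we would need a version of Theorem \ref{tree} for trees of uncountable height. We have also not treated singular $\lambda$, for which the first-order non-structure theorem does hold.

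The cardinal $\kappa$ in Theorem \ref{main} is explicit, but we do not know whether it can be lowered to $h(\LS(\K))$. The cardinal $\chi$ in Corollary \ref{transfer} comes from the axiom of replacement. To compute it, one would need to bound the size of the smallest counterexample to the blueprint extension property.

\end{document}
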